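\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}\medskip}
\newcommand{\pf}{\noindent{\em Proof}: }
\newcommand{\cE}{{\cal E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cN}{{\cal N}}
\newcommand{\E}{{\bf E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\var}{{\rm var}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\gl}{\lambda}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title{The critical window for random independent sets in the discrete hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sample an independent set of the hypercube $Q_d$ from the hard-core distribution with parameter $\gl$, and let $M$ be its number of even vertices minus its number of odd vertices. We determine how the symmetry between the two classes breaks. Set $n=2^d/d$. There is a critical value $\gl_c\sim e/d$ such that the transition takes place in a window of relative width $n^{-1/2}$ around $\gl_c$. If $\gl=\gl_ce^{\tau}$ and $\tau\sqrt n\to t$, then $M/n^{3/4}$ converges in distribution to the law with density proportional to $\exp\{tx^2/4-x^4/48\}$. Just below the window $\Var(M)\sim 2n/|\tau|$, and just above it $|M|\sim n\sqrt{6\tau}$ asymptotically almost surely.

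Inside the window we also find the scaling form of the partition function, the non-Gaussian limit law of the size of the set, and the asymptotics of the influence between distant vertices.

The main step is to show that the model obeys an analytic equation of state up to an error of $2^{-0.89d}$.
\end{abstract}

\section{Introduction and statement of results}

Let $Q_d$ be the hypercube, with vertex set $V=\{0,1\}^d$ and with even and odd classes $\cE$ and $\cO$. The {\em hard-core distribution} ${\rm hc}(\gl)$ gives each independent set $I$ of $Q_d$ probability $\gl^{|I|}/Z_\gl(Q_d)$. For small $\gl$ a typical $I$ is split evenly between $\cE$ and $\cO$, and for large $\gl$ it lies mostly in one of them. This paper is about the passage from the first behaviour to the second, as measured by the {\em imbalance}
$$
M=M(I)=|I\cap\cE|-|I\cap\cO|.
$$

Korshunov and Sapozhenko \cite{KS} showed that one class dominates when $\gl=1$, and Kahn \cite{Kahn} did so for every fixed $\gl>0$. Galvin \cite{Galvin} gave a detailed description of $I$ for $\gl>Cd^{-1/3}\log d$. It was sharpened by Jenssen and Perkins \cite{JP}, and extended to $\gl>Cd^{-1/2}\log^2d$ by Jenssen, Malekshahian and Park \cite{JMP}. Recently Hadas and Peled \cite{HP} proved that one class dominates for $\gl>Cd^{-1}\log d$. In the other direction, Weitz \cite{Weitz} proved that correlations decay below the uniqueness threshold of the $d$-regular tree, which is $(e+o(1))/d$. These results place the transition to within a factor of order $\log d$, but they do not say what happens there.

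Here we find the critical window, which is exponentially narrow, and the limit law inside it. Set
$$
n=2^d/d .
$$
We write $\gl=\gl_ce^{\tau}$, where $\gl_c$ is supplied by Theorem \ref{thm-main}, and distinguish three ranges of $\tau=\tau(d)$:
\begin{eqnarray}
&-\tau_0\le\tau\le-\omega(1)/\sqrt n,&\label{sub}\\
&\tau=(t+o(1))/\sqrt n\quad\mbox{for a fixed real }t,&\label{win}\\
&\omega(1)/\sqrt n\le\tau\le\tau_0.&\label{sup}
\end{eqnarray}
Limits are taken as $d\to\infty$, $\omega(1)$ denotes a quantity tending to infinity, and {\em a.a.s.} means with probability tending to $1$. Let $X_t$ be a random variable with density
$$
\frac1{\Psi(t)}\exp\left\{\frac{tx^2}4-\frac{x^4}{48}\right\},\qquad
\Psi(t)=\int_{-\infty}^\infty\exp\left\{\frac{tx^2}4-\frac{x^4}{48}\right\}dx .
$$

\begin{thm}\label{thm-main}
There are a constant $\tau_0>0$ and a sequence $\gl_c=\gl_c(d)\sim e/d$ for which the following hold when $I$ is drawn from ${\rm hc}(\gl_ce^\tau)$.
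\begin{enumerate}
\item For $\tau$ satisfying (\ref{sub}),
$$
\Var(M)=(1+O(|\tau|)+o(1))\frac{2n}{|\tau|}.
$$
\item For $\tau$ satisfying (\ref{win}), $M/n^{3/4}$ converges in distribution to $X_t$, and $\Var(M)\sim n^{3/2}\,\E X_t^2$.
\item For $\tau$ satisfying (\ref{sup}), a.a.s.
$$
|M|=(1+O(\tau)+o(1))\,n\sqrt{6\tau}.
$$
\end{enumerate}
\end{thm}

Thus $|M|/n^{3/4}$ tends to $0$ in probability below the window and to infinity above it. The transition is continuous, and has the mean-field exponents $1$ for the susceptibility and $1/2$ for the order parameter. The second statement determines $\gl_c$ up to a factor $1+o(n^{-1/2})$. We construct $\gl_c$ as the bifurcation point of an explicit finite system of equations.

The partition function has a scaling limit in the same window, and this gives the law of $|I|$.

\begin{thm}\label{thm-Z}
There is a sequence $R_c=R_c(d)\to1$ such that, uniformly for bounded $t$ and with $\gl=\gl_ce^{t/\sqrt n}$,
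$$
\frac{Z_\gl(Q_d)}{Z_{\gl_c}(Q_d)}\sim\exp\left\{tR_c\sqrt n+\frac{t^2}4\right\}\frac{\Psi(t)}{\Psi(0)} .
$$
For $\tau$ satisfying (\ref{win}), $(|I|-R_cn)/\sqrt n$ converges in distribution to
$t/2+X_t^2/4+\cN/\sqrt2$, where $\cN$ is a standard normal variable independent of $X_t$.
\end{thm}

In the range of \cite{Galvin}, one occupied vertex has a strong effect on the whole cube. The next result shows how this long-range influence begins.

\begin{thm}\label{thm-infl}
For $\tau$ satisfying (\ref{win}), uniformly over vertices $u,v$ at distance at least $d/2$,
$$
\frac{\Pr(u\in I\mid v\in I)}{\Pr(u\in I)}=1\pm\frac{\E X_t^2+o(1)}{\sqrt n},
$$
with the plus sign if $u$ and $v$ are in the same class and the minus sign otherwise.
\end{thm}

Quartic limit laws go back to the Curie--Weiss model \cite{SG,EN}. One is conjectured for the Ising model on high-dimensional tori in \cite{LPS}, and one appears for the hard-core imbalance of random gadgets in \cite{JLY}. For bond percolation on $Q_d$, the width of the critical window and the scaling limit were settled in \cite{HN} and \cite{BBN}. Our methods are different. The proof is self-contained apart from standard inequalities, and the ideas it borrows are credited in Section \ref{sec-over}. We do not treat $\gl$ between $\gl_ce^{\tau_0}$ and the range of \cite{HP}.

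Section \ref{sec-over} outlines the argument. Section \ref{sec-prel} sets up notation and states the main lemma, Lemma \ref{lem-main}. The theorems are deduced from it in Section \ref{sec-thms}, and it is proved in Section \ref{sec-lemma}.

\section{Overview}\label{sec-over}

We start with a heuristic. Write $\gl=e^{1+\alpha}/d$, and give each $I$ the extra weight $e^{hM}$. Suppose that even and odd vertices are occupied with probabilities $(R+m)/d$ and $(R-m)/d$, so that $|I|\approx Rn$ and $M\approx mn$. If the neighbours of a vertex behaved independently, then in the limit we would have
\begin{equation}\label{mf}
R\pm m=\exp\{1+\alpha\pm h-(R\mp m)\}.
\end{equation}
Equivalently, $h=\tanh^{-1}(m/R)-m$ and $1+\alpha=R+\frac12\log(R^2-m^2)$. Near $\alpha=m=0$ this gives
\begin{equation}\label{mf2}
R=1+\frac\alpha2+\frac{m^2}4+\cdots,\qquad h=m\left(-\frac\alpha2+\frac{m^2}{12}+\cdots\right).
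\end{equation}
Since $h$ is the field needed to hold $M$ at $mn$, the probability of this value without the field should be proportional to $\exp\{-n\int_0^mh\}$. This is the law in Theorem \ref{thm-main}.

The difficulty is one of precision. Correlations between nearby vertices are only polynomially small in $d$, while in the window $h$ has order $n^{-3/4}$. We need a version of (\ref{mf2}), with coefficients depending on $d$, whose error is smaller than this.

We first hold $M$ in place by conditioning on $M$ plus an independent Gaussian. This is the Hubbard--Stratonovich device, as in \cite{EN}. Narang and Perkins \cite{NP} recently applied it to the hard-core imbalance for algorithmic purposes. We then study the conditioned measure in five steps.
\begin{enumerate}
\item Once $M$ is known, every Lipschitz function of $I$ is concentrated, with a small power saving. We swap components between two samples, in the spirit of \cite{BS}, and use the exploration argument for uniqueness of the infinite cluster from \cite{AKN,GGR}.
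\item Inside covariances, the indicator of a vertex can be replaced by a function with Lipschitz constant about $2^{-d}$. This comes from a coupling argument of Dobrushin's type \cite{Dob} for $O(d)$ sweeps of the heat-bath dynamics.
\item We write down Weitz's recursion \cite{Weitz} with a memory of $O(d)$ steps. (Bounded memory was used in \cite{RSTVY}.) An inequality of Lasota--Yorke type \cite{LY} shows that its solutions form an analytic family, uniformly in $d$.
\item The true occupation probabilities nearly solve this recursion, and so lie near the family. The error is governed by the variances of the functions from the second step.
\item Linearizing the recursion gives an inequality for those variances that improves on itself. It raises the small power from the first step to the power that we need.
\end{enumerate}

\section{Preliminaries}\label{sec-prel}

We always take $d$ large. Set $N=2^d$ and $J=\lfloor d/\sqrt{\log d}\rfloor$. A quantity is {\em negligible} if it is $O(N^{-C})$ for every constant $C$. Write $e_i$ for the $i$th unit vector, $\partial v$ for the set of neighbours of $v$, and $\sigma_v$ for the indicator of $v\in I$. Set $s_v=1$ on $\cE$ and $s_v=-1$ on $\cO$. For a function $F$ on independent sets let $\nabla_uF=\max|F(I\cup\{u\})-F(I)|$, over those $I$ for which $I\cup\{u\}$ is independent. Then $|F(I)-F(I')|\le\sum_{u\in I\triangle I'}\nabla_uF$.

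Let $p_j(u,v)$ be the $j$-step transition probability of simple random walk on $Q_d$. Its maximum $p_j^*$ is non-increasing in $j$.

\begin{lemma}\label{lem-walk}
\begin{enumerate}
\item For $j\ge1$, $p_j^*\le(j/d)^{j/2}$ and $p_j^*\le2(1+e^{-2j/d})^d/N$.
\item If $\dist(u,v)\ge d/2$ then $p_j(u,v)=O(\sqrt j/N)$.
\item Fix $C$. The probability that a random walk of length at most $Cd$ makes $J$ or more visits to a given set of size at most $d^C$ is negligible.
\end{enumerate}
\end{lemma}

\pf Diagonalizing the walk gives $p_j^*\le N^{-1}\sum_k\binom dk|1-2k/d|^j$. The two bounds in the first statement follow from Khintchine's inequality and from $1-x\le e^{-x}$, respectively.

For the second, the walk run for a Poisson number of steps with mean $j$ ends at $v$ with probability $N^{-1}(1+a)^{d-k}(1-a)^k\le1/N$, where $a=e^{-2j/d}$ and $k=\dist(u,v)$. The number of steps equals $j$ with probability $\Omega(j^{-1/2})$.

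For the third, choose a constant $k$ with $d^Cp_k^*\le d^{-2}$. Among $J$ visits there are $\lfloor J/k\rfloor-1$ whose times are at least $k$ and at least $k$ apart. A union bound over these times gives probability at most $(C/d)^{\lfloor J/k\rfloor-1}$. \qed

We use the Azuma--Hoeffding inequality in the following form \cite{McD}.

\begin{lemma}\label{lem-azuma}
Suppose that the $i$th increment of a martingale lies, given the past, in an interval of length $a_i$. Then its final value differs from its mean by $x$ or more with probability at most $2\exp\{-2x^2/\sum a_i^2\}$. In particular this bound holds for a function of independent variables that changes by at most $a_i$ when the $i$th variable is changed.
\end{lemma}

Let $\gl=e^{1+\alpha}/d$, where $|\alpha|\le\alpha_0$ for a small constant $\alpha_0$, and let $|\xi|\le1/d$. Write $\mu=\mu_{\alpha,\xi}$ for the distribution on independent sets with weights $\gl^{|I|}e^{\xi M}$. Set
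$$
B=N^{0.55},\qquad Y=M+B\cN,
$$
where $I$ is drawn from $\mu$ and $\cN$ is an independent standard normal. The density of $Y$ is $W(y)/(B\sqrt{2\pi})$, where $W(y)=\mu(e^{-(M-y)^2/2B^2})$. Given $Y=y$, the law of $I$ is
$$
\nu=\nu_y=W(y)^{-1}e^{-(M-y)^2/2B^2}\mu .
$$
This law is invariant under translation by even vertices. Write $\nu_S$ for $\nu$ conditioned on $I\cap S=\emptyset$, and $\Var_S$, $\Cov_S$ for the corresponding variance and covariance. Set
\begin{equation}\label{defs}
m(y)=\frac{\nu_y(M)}n,\qquad \bar R(y)=\frac{\nu_y(|I|)}n,\qquad h(y)=\xi+\frac{y-nm(y)}{B^2}.
\end{equation}

Say that $y$ is {\em typical} if $W(y)\ge N^{-10}$. Since $|M|\le N/2$, a typical $y$ has $|y|\le N$, and
\begin{equation}\label{atyp}
\E\left((N+|Y|)^4;\ Y\mbox{ not typical}\right)=O(N^{-5}).
\end{equation}
Let $y$ be typical. Under $\nu$, given the rest of $I$, a vertex with no occupied neighbour is occupied with probability between $p^-$ and $p^+$, where $p^\pm=e^{1\pm2\alpha_0}/d\le3/d$. So for $|S|\le d^4$,
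\begin{equation}\label{dom}
\nu_S\le N^{10}e^{d^4}e^{-(M-y)^2/2B^2}\mu .
\end{equation}
In particular $\nu_S(|M-y|>d^3B)$ is negligible, and
\begin{equation}\label{loc}
\nu_S((M-y)^2)\le2d^6B^2,\quad |m(y)-y/n|\le N^{-0.44},\quad |h(y)-\xi|\le N^{-0.5}.
\end{equation}

The following equation of state is our main lemma.

\begin{lemma}\label{lem-main}
There are constants $0<c\le0.1$ and $0<\alpha_0<q_0/100$, and for each large $d$ smooth real functions $\Phi(\alpha,q)$ and $R(\alpha,q)$ on $[-\alpha_0,\alpha_0]\times[0,q_0]$, with the following properties.
\begin{enumerate}
\item[(a)] As $d\to\infty$, $\Phi(0,0)\to0$ and $R(0,0)\to1$, and the gradients of $\Phi$ and $R$ at the origin tend to $(-\frac12,\frac1{12})$ and $(\frac12,\frac14)$. The first partial derivatives are everywhere within $10^{-3}$ of these values, and the second derivatives are $O(1)$.
\item[(b)] If $|\alpha|\le\alpha_0$, $|\xi|\le1/d$ and $y$ is typical, then $m=m(y)$ satisfies $m^2\le q_0$. With $H(\alpha,m)=m\Phi(\alpha,m^2)$,
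\begin{equation}\label{eos}
|h(y)-H(\alpha,m)|+|\bar R(y)-R(\alpha,m^2)|\le N^{-3c/2}.
\end{equation}
Also $\nu_y\left(\left||I|-n\bar R(y)\right|>11N^{1-c}\right)$ is negligible.
\item[(c)] If in addition $\partial_mH(\alpha,m)\ge-d^{-2}$, then the left side of (\ref{eos}) is at most $N^{-0.89}$, and $|\Cov_{\nu_y}(\sigma_u,\sigma_v)|\le N^{-0.89}$ whenever $\dist(u,v)\ge d/2$.
\end{enumerate}
\end{lemma}

\section{Proofs of the main theorems}\label{sec-thms}

By Lemma \ref{lem-main}(a), $\Phi(\cdot,0)$ has a unique zero $\alpha_c$, and $\alpha_c=o(1)$. Set
$$
\gl_c=e^{1+\alpha_c}/d,\qquad R_c=R(\alpha_c,0),\qquad\tau_0=\alpha_0/2 .
$$
With $\alpha=\alpha_c+\tau$ we have
\begin{eqnarray}
\Phi(\alpha,q)&=&-(\tfrac12+o(1))\tau+(\tfrac1{12}+o(1))q+O(\tau^2+q^2),\label{Phi}\\
R(\alpha,q)&=&R_c+(\tfrac12+o(1))\tau+(\tfrac14+o(1))q+O(\tau^2+q^2).\label{R}
\end{eqnarray}
Unless stated otherwise we take $\xi=0$. Then $W$ is even, $(\log W)'=-h$, and $m(y)$ is odd and increasing. If $\tau\le d^{-2}$ then $\partial_mH\ge\Phi(\alpha,0)\ge-d^{-2}$. In that case Lemma \ref{lem-main}(c) applies to every typical $y$, and gives
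\begin{equation}\label{sharp}
|h(y)-m(y)\Phi(\alpha,m(y)^2)|\le\eta_0:=N^{-0.89}.
\end{equation}

\subsection{Proof of Theorem \ref{thm-main}}

We begin with $\tau$ satisfying (\ref{win}). Write $y=xn^{3/4}$. By (\ref{loc}), (\ref{Phi}) and (\ref{sharp}), for typical $y$,
$$
n^{3/4}h(y)=-\frac{tx}2+\frac{x^3}{12}+o(1)
$$
uniformly for bounded $x$. Since $\Phi(\alpha,q)\ge q/13-|\tau|$, there is also $x_0=x_0(t)$ such that $n^{3/4}h(y)\ge x^3/20$ for typical $y$ with $x\ge x_0$.

The maximum of $W$ is at least $1/N$, so it is attained at a typical point, which must have $|x|\le x_0$. As we move from there through a bounded range of $x$, $\log W$ changes by $O(1)$, so we never leave the typical set. Moreover, if a point with $x>x_0$ is typical then so are all points between $x_0$ and $x$, because $W$ increases as we move left.

It follows that $W(y)/W(0)\to\exp\{tx^2/4-x^4/48\}$ locally uniformly, and that $W(y)/W(0)=O(e^{-x^4/80})$ on the typical set. With (\ref{atyp}), this shows that $Y/n^{3/4}$ converges to $X_t$ in distribution and in its first four moments. The same holds for $M/n^{3/4}$, since $B=o(n^{3/4})$. For later use we note that, by (\ref{loc}),
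\begin{equation}\label{mom}
\E\,m(Y)^2=(\E X_t^2+o(1))/\sqrt n,\qquad\E\,m(Y)^4=O(1/n).
\end{equation}

Next let $\tau$ satisfy (\ref{sub}). Set $\Phi_0=\Phi(\alpha,0)$ and $\Sigma=n/\Phi_0+B^2$. Then $n\Phi_0^2\to\infty$ and $\eta_0\sqrt\Sigma=o(1)$. For typical $y\ge0$ we have $h\ge\Phi_0m-\eta_0$ and $y=nm+B^2h$, so
$$
h(y)\ge\frac y\Sigma-\eta_0,\qquad 0\le m(y)\le\frac{y+B^2\eta_0}{\Phi_0\Sigma}.
$$
Integration by parts gives $\E(Yh(Y))=1$ and $\E(Y^3h(Y))=3\E Y^2$. The second identity and (\ref{atyp}) give $\E Y^4/\Sigma\le3\E Y^2+\eta_0\E|Y|^3+o(1)$, whence $\E Y^4=O(\Sigma^2)$. The first identity and (\ref{sharp}) then give
$$
1=\Phi_0\E(Ym(Y))+O\left(\frac1{\Phi_0^3\Sigma}+\eta_0\sqrt\Sigma\right)+o(1)=\Phi_0\E(Ym(Y))+o(1).
$$
But $n\E(Ym(Y))=\E(YM)=\Var(M)$. So $\Var(M)\sim n/\Phi_0$, and (\ref{Phi}) gives the first statement.

\medskip

Finally let $\tau$ satisfy (\ref{sup}). Let $m_\tau>0$ solve $\Phi(\alpha,m_\tau^2)=0$, so that $m_\tau^2=(6+O(\tau)+o(1))\tau$. Since $B=o(nm_\tau)$, it is enough to show that a.a.s. $|Y|\sim nm_\tau$.

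Suppose first that $\tau\le d^{-2}$, and fix a small $\kappa>0$. By (\ref{loc}) and (\ref{sharp}), a typical $y\in[0,(1-\kappa)nm_\tau]$ has $h\le\eta_0$. It has $h<0$ if $y\ge N^{0.7}$, and $h\le-\Omega(\tau^{3/2})$ if $y\ge\kappa nm_\tau$. So as we move right through typical points of this interval, $\log W$ decreases by at most $\eta_0N^{0.7}=o(1)$ in total. Hence if $W(y)\ge N^{-9}$ and $0\le y\le(1-3\kappa)nm_\tau$, all of $[y,y+2\kappa nm_\tau]$ is typical, and
$$
W(y+2\kappa nm_\tau)\ge e^{\Omega(n\tau^2)}W(y).
$$
Likewise $h\ge\Omega(\tau^{3/2})$ at typical points beyond $(1+\kappa)nm_\tau$. So $W(y-2\kappa nm_\tau)\ge e^{\Omega(n\tau^2)}W(y)$ for typical $y\ge(1+3\kappa)nm_\tau$. Integrating these two inequalities shows that a.a.s. $\left||Y|-nm_\tau\right|\le3\kappa nm_\tau$.

Now suppose that $\tau>d^{-2}$. By (\ref{loc}) and (\ref{eos}), for each typical $y$ the number $m(y)$ is within $N^{-c}$ of $0$, $m_\tau$ or $-m_\tau$. We must show that the first case has probability $o(1)$. Set $R_0=R(\alpha,0)$. By Lemma \ref{lem-main}(b) it suffices to show that
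\begin{equation}\label{low}
\mu_{\alpha,0}(|I|\le n(R_0+0.1\tau))=o(1).
\end{equation}

Consider the parameters $\alpha'=\alpha_c+\tau/2$ and $\xi=N^{-c}$, for which $\Pr(Y\ge0)\ge1/2$. A typical $y\ge0$ now has $H(\alpha',m)\ge\xi/2$ and $m\ge-N^{-0.44}$, and so $m>m_{\tau/2}$. By Lemma \ref{lem-main}(a), $R(\alpha',m^2)\ge R_0+0.45\tau$. So the event $|I|\ge n(R_0+0.4\tau)$ has probability at least $1/3$ under $\mu_{\alpha',\xi}$, and at least $e^{-\xi N}/3$ under $\mu_{\alpha',0}$. Reweighting by $e^{\tau|I|/2}$, we bound the left side of (\ref{low}) by $3\exp\{N^{1-c}-0.15\tau^2n\}=o(1)$. \qed

\subsection{Proof of Theorem \ref{thm-Z}}

For $\tau$ satisfying (\ref{win}), Lemma \ref{lem-main}(c), (\ref{atyp}), (\ref{R}) and (\ref{mom}) give
$$
\frac{\E|I|-R_cn}{\sqrt n}\longrightarrow\frac t2+\frac{\E X_t^2}4=\frac{d}{dt}\left(\frac{t^2}4+\log\Psi(t)\right).
$$
This holds along every sequence with $\tau\sqrt n\to t$, so the convergence is uniform for bounded $t$. Since $\E|I|$ is the derivative of $\log Z_\gl(Q_d)$ with respect to $\tau$, integration gives the first statement. It follows that for each real $a$,
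$$
\E\exp\left\{a\frac{|I|-R_cn}{\sqrt n}\right\}\longrightarrow e^{at/2+a^2/4}\,\frac{\Psi(t+a)}{\Psi(t)} .
$$
The right side is the moment generating function of $t/2+X_t^2/4+\cN/\sqrt2$. \qed

\subsection{Proof of Theorem \ref{thm-infl}}

By translation invariance, $\nu_y(\sigma_u)=(\bar R(y)+s_um(y))/d$. Here $\bar R$ is even and $m$ is odd. Conditioning on $Y$ and using Lemma \ref{lem-main}(c), we get
$$
\Cov(\sigma_u,\sigma_v)=d^{-2}\left(s_us_v\E\,m(Y)^2+\Var(\bar R(Y))\right)+O(\eta_0).
$$
By (\ref{R}) and (\ref{mom}), $\Var(\bar R(Y))=O(1/n)$ and $\Pr(u\in I)\sim1/d$. Dividing by $\Pr(u\in I)\Pr(v\in I)$ and using (\ref{mom}) again gives the theorem. \qed

\section{Proof of Lemma \ref{lem-main}}\label{sec-lemma}

Fix $\alpha$, $\xi$ and a typical $y$. All estimates are uniform in these. The absolute constant $c$ comes from Lemma \ref{lem-two}. We then choose constants
$$
c\gg\varepsilon\gg1/A\gg\rho\gg q_0\gg\delta\gg1/r\gg\alpha_0>0,
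$$
each small enough in terms of those before it, with $A$ and $r$ even integers. Set $L=Ad$.

We write $x\lesssim x'$, or $x=\tO(x')$, if $|x|\le N^{C\varepsilon}x'$ for an absolute constant $C$ and all large $d$. This notation absorbs powers of $d$, factors $e^{O(J)}$, and $(1+5\rho)^{3L}$. Set
$$
\Gamma(u,v)=\frac1N+\sum_{j=0}^Lp_j(u,v).
$$
The row sums of $\Gamma$ are $L+2$, and $p^*_{L/2}\lesssim1/N$ by Lemma \ref{lem-walk}. So if $u$ is fixed and $v$ is the end of a random walk of at least $L$ steps, then
\begin{equation}\label{far}
\E\,\Gamma(u,v)\lesssim1/N.
\end{equation}

\subsection{Concentration given the imbalance}

\begin{lemma}\label{lem-two}
There is an absolute constant $0<c\le0.1$ such that the following holds with $\Delta=N^{1-c}$. Let $\nabla_uF\le1$ for all $u$, and let $I,I'$ be independent samples from $\mu$. Then the event
$$
\cA=\{|M(I)-M(I')|\le\Delta,\ |F(I)-F(I')|\ge10\Delta\}
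$$
has probability less than $\exp\{-N^{0.1}\}$.
\end{lemma}

\pf Encode $(I,I')$ by $P^+=(I\cap\cE)\cup(I'\cap\cO)$ and $P^-=(I\cap\cO)\cup(I'\cap\cE)$. The only constraint is that no edge joins $P^+$ to $P^-$. Each membership of a vertex $v$ in $P^+$ or $P^-$ carries weight $\gl_v=\gl e^{s_v\xi}\in[2/d,3/d]$. Vertices of $P^+\cap P^-$ are isolated in $P^+\cup P^-$. Given this union and this intersection, every other component of the union belongs to $P^+$ or to $P^-$ according to an independent fair coin.

Call a component {\em large} if it has at least $\sqrt N$ vertices, and let $X^\pm$ be the union of the large components of $P^\pm$. Condition on everything except the coins of the small components. Then $M(I)-M(I')=|P^+|-|P^-|$ has mean $|X^+|-|X^-|$. Reversing all these coins exchanges $I$ and $I'$ outside $X^+\cup X^-$, so the mean of $F(I)-F(I')$ has absolute value at most $|X^+|+|X^-|$. By Lemma \ref{lem-azuma}, both differences are within $\Delta$ of their means except with probability $4\exp\{-N^{0.3}/2\}$. Outside this exceptional event, a pair within Hamming distance $\Delta$ of $\cA$ has $|X^+|,|X^-|\ge2\Delta$.

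Suppose that $\Pr(\cA)\ge\exp\{-N^{0.1}\}$. Let $\pi$ be the law of $(I,I')$ reweighted by $e^{-\dist(\cdot,\cA)}$. Its density is at most $\exp\{N^{0.1}-\dist(\cdot,\cA)\}$, and so
$$
\pi(|X^+|,|X^-|\ge2\Delta)\ge1/2 .
$$
A legal insertion of a vertex in $P^+$ or $P^-$ multiplies $\pi$ by a factor between $1/(2d)$ and $9/d$. In particular, any $k$ given vertices all lie in $P^+$ with $\pi$-probability at most $(9/d)^k$.

A {\em contact} is a vertex with neighbours in both $X^+$ and $X^-$, and none in $P^-\setminus X^-$. We show first that $\pi$ produces many contacts, and then that having many contacts is too unlikely for this to be possible.

\medskip

Set $j_0=\lfloor2\sqrt c\,d\rfloor$. Lemma \ref{lem-azuma}, applied to the distance from a set, shows that any two sets of at least $\Delta$ vertices are within distance $j_0$. So when $|X^+|,|X^-|\ge2\Delta$, at least $\Delta$ vertices of $X^+$ are within distance $j_0$ of $X^-$.

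An {\em approach} is a geodesic $v_0,\ldots,v_j$, with $1\le j\le j_0$ and $v_0\in X^+$, in which $v_j$ is the first vertex with a neighbour in $X^-$. Give it weight $d^{-j}$. There are $k!$ geodesics from a vertex of $X^+$ to a vertex of $X^-$ at distance $k\le j_0$. Each begins with an approach, and an approach of length $j$ begins at most $d^{k-j}$ of them. So the expected total weight of the approaches is at least $\frac12\Delta\,j_0!/d^{j_0}$.

Given an approach, delete from $P^-\setminus X^-$ all neighbours of $v_1,\ldots,v_j$, and add $v_1,\ldots,v_{j-1}$ to $P^+$. The result is a legal pair in which $v_j$ is a contact. For a given geodesic and a given result, the possible original pairs have total $\pi$-measure at most $(1+2d)^j(1+9/d)^{dj}\le(Cd)^j$ times that of the result. (In this proof $C$ denotes absolute constants, independent of $c$.) Therefore
$$
\frac{\Delta\,j_0!}{2d^{j_0}}\le\sum_{j\le j_0}C^j\sum_v\pi\left({\bf 1}_{\{v\ {\rm is\ a\ contact}\}}\Lambda_j(v)\right),
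$$
where $\Lambda_j(v)$ counts geodesics of length $j$ from $v$ whose other vertices are all in $P^+$.

Two geodesics from $v$ can meet only at equal indices, and at most $d^{j-k}$ of them agree with a given one at $k$ specified positive indices. So $\pi(\Lambda_j(v)^2)\le\sum_k\binom jkd^{2j-k}(9/d)^{2j-k}\le C^j$. By Cauchy--Schwarz the expected number of contacts under $\pi$ is at least $N^{1-2c}(j_0/(Cd))^{2j_0}$. We fix $c$ so small that this exceeds $2N^{0.9}$. Then there are at least $N^{0.9}$ contacts with $\pi$-probability at least $N^{-0.1}$, and so with probability at least $\exp\{-2N^{0.1}\}$ under the original law.

\medskip

Now move $X^-$ from $P^-$ to $P^+$. This map preserves weight and is at most $2^{\sqrt N}$-to-one. So with probability at least $e^{-\sqrt N}$ the following happens: there are two disjoint families of components of $P^+$, with at most $\sqrt N$ members in all, and $N^{0.9}$ vertices that are adjacent to both families and have no neighbour in $P^-$.

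Condition on $P^-$. Then $P^+$ is independent site percolation on the vertices with no neighbour in $P^-$, with densities $a_v=\gl_v/(1+\gl_v)\ge1/d$. For a set $U$ of such vertices, explore the components of $P^+$ that meet $U$, one vertex at a time. Let $\Theta(U)$ be the sum of ${\bf 1}_{\{v\in P^+\}}-a_v$ over the vertices examined. This is a martingale stopped after at most $N$ steps. By Lemma \ref{lem-azuma} and a union bound, with probability at least $1-\exp\{-N^{0.6}\}$ we have $|\Theta(U)|\le N^{0.8}$ for all $U$ with $|U|\le\sqrt N$.

But let $U_1$ and $U_2$ consist of one vertex from each component in the two families. The vertices examined in both explorations are not in $P^+$, and there are at least $N^{0.9}$ of them. So
$$
\Theta(U_1\cup U_2)-\Theta(U_1)-\Theta(U_2)\ge N^{0.9}/d>3N^{0.8}.
$$
Since $e^{-\sqrt N}>\exp\{-N^{0.6}\}$, we have a contradiction. \qed

\begin{cor}\label{cor-conc}
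If $|S|\le d^4$ and $\nabla_uF\le1$ for all $u$, then $\nu_S(|F-\nu_S(F)|>11N^{1-c})$ is negligible.
\end{cor}

\pf By (\ref{dom}), except with negligible probability two independent samples from $\nu_S$ avoid $\cA$ and have imbalances within $\Delta$ of each other. So $(|F(I)-F(I')|-10\Delta)_+$ has negligible mean. By Jensen's inequality so does $(|F-\nu_S(F)|-10\Delta)_+$. \qed

Taking $F=|I|$ gives the last assertion of Lemma \ref{lem-main}(b).

\subsection{Smoothing by the dynamics}

Set
$$
z(S,v)=-\log\nu_{S\cup\{v\}}(I\cap\partial v=\emptyset)\in[0,3],\qquad q(S,v)=\sum_{j=1}^r\sum_{u\in S}p_j(v,u).
$$
Say that $v$ is {\em remote} from $S$ if $q(S,v)\le1/\log\log d$. The set $S^*=\{v:q(S,v)>1/d\}$ has size at most $rd|S|$.

We run the heat-bath dynamics for $\nu_S$ in rounds. Each round updates the vertices of one class, one at a time in a fixed order, and the classes alternate. The update $(v,j)$ of $v$ in round $j$ uses an independent uniform variable $U_{v,j}\in[0,1]$. It leaves $v$ occupied exactly when $v\notin S$, no neighbour of $v$ is occupied, and $U_{v,j}$ is below a threshold in $[p^-,p^+]$. The threshold is a $B^{-2}$-Lipschitz function of the imbalance of the other vertices.

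Declare every pair $(v,0)$ {\em possible} and none {\em sure}. For $j\ge1$ and $v\notin S$, declare $(v,j)$ possible if $U_{v,j}\le p^+$ and no $(u,j-1)$ with $u\in\partial v$ is sure. Declare it sure if $U_{v,j}\le p^-$ and no such pair is possible. Whatever the initial state, a sure update leaves its vertex occupied, and an update that leaves its vertex occupied is possible.

\begin{lemma}\label{lem-local}
If $v$ is remote from $S$ then $|z(S,v)-1|\le\delta$. Also, let $v_0,\ldots,v_j$ be a geodesic of vertices remote from $S$, with $j\in\{r-1,r\}$ and with $v_i$ updated in round $i$. Then $(v_1,1),\ldots,(v_j,j)$ are all possible with probability at most $\frac12e^{\delta r}d^{-j}$.
\end{lemma}

\pf Let $\phi(x)=e^{1-x}$. The derivative of $\phi\circ\phi$ is $\phi e^{1-\phi}$, which is less than $1$ except at the fixed point $x=1$. So the sequences given by $l_0=0$, $l_0'=\infty$, $l_{i+1}=\phi(l_i')$ and $l'_{i+1}=\phi(l_i)$ both tend to $1$.

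Call $(u,i)$ {\em marked} if $U_{u,i}\le p^+$. For the second statement, condition on the $j$ pairs of the geodesic being marked, an event of probability $(p^+)^j$. From each of them explore backwards to round $1$, passing from $(u,i)$ to the marked pairs $(u',i-1)$ with $u'\in\partial u$ that are not pairs of the geodesic.

The expected number of pairs found is $O(1)$, and the expected number found in $S$ is $o(1)$ by remoteness. With probability $1-o(1)$ the steps of the geodesic and of the exploration all use different coordinates, and then no marked pair is reached twice. So, uniformly as $d\to\infty$, the explorations converge to independent Galton--Watson trees with Poisson offspring of mean $dp^+$.

Now let $\alpha_0\to0$ with $r$ fixed. In the limit the numbers of sure and of possible children of a pair in round $i+1$ are Poisson with means $l_i$ and $l_i'$. So in this double limit, $d^j$ times the probability in question is at most $\exp\{\sum_{i<j}(1-l_i)\}$. This is less than $\frac14e^{\delta r}$ for large $r$.

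For the first statement, run $r$ rounds of the stationary dynamics for $\nu_{S\cup\{v\}}$, ending with the class of $\partial v$, and explore from $v$ in the same way. (Note that $q(\{v\},v)\le r/d$.) In the same limit, the probability that $\partial v$ is unoccupied lies between $e^{-l_r'}$ and $e^{-l_r}$. \qed

\begin{lemma}\label{lem-smooth}
For $|S|\le d^4$ and $v\in V$ there is a function $F_{S,v}$ on independent sets, with values in $[0,1]$, such that $\nabla_uF_{S,v}\lesssim1/N$ for all $u$ and, for every function $g$,
\begin{equation}\label{smooth}
|\Cov_S(g,\sigma_v)-\Cov_S(g,F_{S,v})|\lesssim\sum_u\Gamma(u,v)\nabla_ug .
\end{equation}
\end{lemma}

\pf A {\em block} is $r$ rounds. Let $F_{S,v}(I)$ be the expectation of $\sigma_v$ after $\lfloor L/r\rfloor$ blocks, starting from $I\setminus S$.

Run one block from two states that differ only at $u$, using the same uniform variables. Let $D(u,w)$ be the largest probability, over such pairs of states, that they end up differing at $w$. Then the transition operator $P$ of a block satisfies $\nabla_u(Pf)\le\sum_wD(u,w)\nabla_wf$.

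Call a disagreement {\em spontaneous} if it is created at a vertex whose neighbours all agree. Let $a_j$ be the expected number of disagreements created up to round $j$, counting the initial one. Then $a_j\le4a_{j-1}+(N/B^2)a_j$, so $a_r\le5^r$. Hence each update creates a spontaneous disagreement with probability $O(B^{-2})$.

Any other update that creates a disagreement is possible, and has a disagreeing neighbour in the previous round. Trace a disagreement at $w$ backwards. We reach either a spontaneous disagreement, or $(u,0)$ along a walk of length $r-1$ or $r$. A given walk of length $j$ has all its updates possible with probability at most $(3/d)^j$, whatever happened before. Call a walk {\em good} if it is a geodesic avoiding $S^*$. By Lemma \ref{lem-local}, $D\le D_1+D_2$, where $D_2$ has constant entries $O(B^{-2})$ and
$$
D_1(u,w)=\frac{e^{\delta r}}2\sum_{j\in\{r-1,r\}}\ \sum_{\gamma}d^{-j}(2\cdot3^r)^{{\bf 1}\{\gamma\ {\rm not\ good}\}} .
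$$
The inner sum is over the walks $\gamma$ of length $j$ from $u$ to $w$.

Let $k\le L/r$. Then $D_1^k(u,w)$ is $e^{\delta rk}$ times an expectation over a random walk made of $k$ pieces, each of length $r-1$ or $r$. The pieces fail to be geodesics independently, each with probability $O(1/d)$. By this and Lemma \ref{lem-walk}, the probability that more than $3J$ pieces are not good is negligible. The weight of any walk is at most $6^L=N^{O(1)}$. So
$$
D_1^k(u,w)\lesssim\frac1N+\sum_{k(r-1)\le j\le kr}p_j(u,w).
$$
In particular $D_1^k$ has row and column sums $\tO(1)$. Since $N/B^2=N^{-0.1}$, the terms of $(D_1+D_2)^k$ that involve $D_2$ contribute $\tO(B^{-2})$ to each entry. So $D^k$ obeys the same bound. Taking $k=\lfloor L/r\rfloor$ gives $\nabla_uF_{S,v}\lesssim1/N$.

Let $f_i$ be the expectation of the final value of $\sigma_v$, given the state $i$ single updates before the end. For part of a block, the tracing argument bounds the analogue of $D$ by $O(B^{-2}+\sum_{j\le r}p_j)$. Hence $\nabla_uf_i\lesssim\Gamma(u,v)$ for all $i$. If the update leading from $f_i$ to $f_{i+1}$ is at $u$, then $f_{i+1}$ is the conditional $\nu_S$-expectation of $f_i$ given $I\setminus\{u\}$. So $|\Cov_S(g,f_i)-\Cov_S(g,f_{i+1})|\le\nabla_ug\,\nabla_uf_i$. Each vertex is updated at most $L$ times, and (\ref{smooth}) follows. \qed

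For $1\le k\le1/c+2$ set
$$
\beta_k^2=\max\{\Var_S(F_{S,v}):\ |S|\le kd^3,\ v\in V\}.
$$
By Corollary \ref{cor-conc}, outside an event of negligible $\nu_S$-probability,
\begin{equation}\label{Fsmall}
|F_{S,v}-\nu_S(F_{S,v})|\lesssim N^{-c}.
\end{equation}
So $\beta_k\lesssim N^{-c}$. Applying (\ref{smooth}) twice gives, for $|S|\le kd^3$,
\begin{equation}\label{cov}
|\Cov_S(\sigma_u,\sigma_v)|\lesssim\Gamma(u,v)+\beta_k^2 .
\end{equation}

\subsection{A recursion with finite memory}\label{sec-rec}

For a walk $\gamma=(v_0,\ldots,v_\ell)$ with $v_{j+1}=v_j+e_{i_{j+1}}$, set $s(\gamma)=s_{v_\ell}$ and
$$
S_j=\{v_j\}\cup\{v_j+e_i:i<i_{j+1}\},\qquad S(\gamma)=\bigcup_{j<\ell}S_j .
$$
Say that $\gamma$ is {\em tame} if at most $J$ indices $j<\ell$ have $\dist(v_j,v_\ell)\le r+1$. By Lemma \ref{lem-walk} applied to the reversed walk, a random walk of length $O(d)$ is tame except with negligible probability. For $w\ne v$ and $j\ge1$, a random walk from $v$ is in $\{w\}\cup\partial w$ at time $j$ with probability at most $3/d$. So
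\begin{equation}\label{tame}
q(S(\gamma),v_\ell)\le3rJ/d\quad\mbox{if $\gamma$ is self-avoiding and tame.}
\end{equation}

Let $\cW$ be the set of walks of length at most $L$. For $\gamma\in\cW$ and $i\in[d]$, form $\gamma i\in\cW$ by appending the step $e_i$, and then dropping the first step if the length exceeds $L$. Extend this notation to words $\omega$ over $[d]$.

We need a truncated form of the indicator of $v_\ell\notin S(\gamma)$. Among the indices $j<\ell-1$ with $1\le\dist(v_j,v_{\ell-1})\le2$, take the last $J$ (or all, if there are fewer). Set $\chi(\gamma)=0$ if $v_\ell\in S_j$ for one of these, and $\chi(\gamma)=1$ otherwise. Two properties are immediate.
\begin{itemize}
\item For each $\gamma$, at most $2J$ letters $i$ have $\chi(\gamma i)=0$.
\item If $(v_0,\ldots,v_{\ell-1})$ is self-avoiding and tame, then $\chi(\gamma)$ is the indicator of $v_\ell\notin S(\gamma)$.
\end{itemize}

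For functions $b,f$ on $\cW$ define
$$
K_bf(\gamma)=\frac1d\sum_{i=1}^d\chi(\gamma i)b(\gamma i)f(\gamma i),\qquad
|f|_*=\max_{v,\ \ell\le L}\E\left(|f(\gamma)|;\ \gamma\mbox{ self-avoiding}\right),
$$
where in the second formula $\gamma$ is a random walk of length $\ell$ from $v$. If all initial segments of a walk of length at most $L$ are tame, then $\chi$ vanishes at its first repeated vertex, whatever came before the walk. Hence, if $\|b\|_\infty\le2$ and $\|f\|_\infty\le N^{O(1)}$, then up to negligible additive errors
\begin{equation}\label{star}
|K_bf|_*\le\|b\|_\infty|f|_*,\qquad\left\|K_1^L|f|\right\|_\infty\le|f|_* .
\end{equation}

Call $f$ {\em invariant} if it depends only on $s(\gamma)$ and the sequence of steps. Write $f_+$ and $f_-$ for its values on the even and odd walks of length $0$. With $\theta=e^{-1/(10A)}$, define for invariant $f$
$$
\var_j(f)=\max_{\gamma,\gamma'}\E|f(\gamma\omega)-f(\gamma'\omega)|,\qquad[f]=\max_{j\ge0}\theta^{-j}\var_j(f),
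$$
and set $\|f\|=\|f\|_\infty+[f]$. Here $\gamma,\gamma'\in\cW$ have the same endpoint, and $\omega$ is a uniform word of length $j$. Note that $\var_j(f)=0$ for $j\ge L$, and that $|f(\gamma)-f_{s(\gamma)}|\le[f]$.

We claim that $\var_j(\chi)=o(1)\theta^j$, uniformly in $j\ge1$. For $j<20$ use $\var_j(\chi)\le4J/d$. In general $\chi(\gamma\omega)=\chi(\gamma'\omega)$ unless the new endpoint is within distance $1$ of $\gamma$ or $\gamma'$, so $\var_j(\chi)=O(d^2p_j^*)$. By Lemma \ref{lem-walk}, $\theta^{-j}p_j^*$ is $O(d^{-10})$ for $20\le j\le d/3$, and is $O(e^{d/10}3^{-d/6})$ for $d/3<j\le L$. This proves the claim.

Consequently, for invariant $b$ and $f$ with $\|b\|_\infty\le2$, and for $j\ge0$,
\begin{equation}\label{LY}
\var_j(K_bf)\le\var_{j+1}(\chi bf)\le\|b\|_\infty\var_{j+1}(f)+\theta^j([b]+o(1))\|f\|_\infty .
\end{equation}
The same bound holds if the coefficient $b$ of $K_b$ is multiplied by a sign depending only on the last step. Suppose that $f^{i+1}=K_{b^i}f^i$ for $0\le i<L$, where $\|b^i\|_\infty\le1+5\rho$ and $[b^i]\le1$, and such signs are allowed. Since $\theta(1+5\rho)<1$, iterating (\ref{LY}) gives
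\begin{equation}\label{reg}
[f^L]=O\left(\max_{i<L}\|f^i\|_\infty\right).
\end{equation}

For complex $\alpha,h$ with $|\alpha|,|h|<\rho$, the recursion is the map
$$
Tz=K_1(\psi(z)),\qquad\psi(z)=d\log\left(1+d^{-1}e^{1+\alpha+sh-z}\right),
$$
on invariant functions $z$, where $s=s(\gamma)$. On the disc $|z-1|\le2\rho$ we have $|\psi|,|\psi'|,|\psi''|\le1+5\rho$. So for $z$ with values in this disc,
\begin{equation}\label{LY2}
\var_j(Tz)\le(1+5\rho)\var_{j+1}(z)+o(1)\theta^j .
\end{equation}
For two such functions, averaging $\psi'$ along the segment between them gives
\begin{equation}\label{diff}
Tz-Tz'=K_b(z-z'),\quad\mbox{with }\|b\|_\infty\le1+5\rho,\ \ [b]\le2\max\{[z],[z']\}.
\end{equation}

Prescribe complex values $z_\pm$ with $|z_\pm-1|<\rho$. On the invariant functions with these values and with $[z]\le\rho$, consider the map $z\mapsto Tz-(Tz)_s+z_s$. By (\ref{LY2}) it preserves this set. By (\ref{LY}) and (\ref{diff}) it contracts $[\,\cdot\,]$ by a factor $\theta(1+5\rho)+2\rho+o(1)<1$. Its fixed point $\hat z$ is holomorphic in $(z_+,z_-,h,\alpha)$, being a uniform limit of holomorphic iterates, and $[\hat z]=o(1)$ by (\ref{LY2}). With $b=-\psi'(\hat z)$, set
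$$
\Xi(z_+,z_-,h,\alpha)=\left(z_+-(T\hat z)_+,\ z_--(T\hat z)_-,\ \tfrac12(b_+-b_-),\ \alpha\right).
$$

As $d\to\infty$, both $b_\pm$ and $(T\hat z)_\mp$ converge uniformly to $e^{1+\alpha\pm h-z_\pm}$. The limit of $\Xi$ vanishes at $(1,1,0,0)$. Its derivative there is the invertible map
$$
(z_+,z_-,h,\alpha)\mapsto\left(z_++z_-+h-\alpha,\ z_++z_--h-\alpha,\ h+\tfrac12(z_--z_+),\ \alpha\right).
$$
By Cauchy's estimates the derivatives of $\Xi$ converge too. So there is a ball about $(1,1,0,0)$, with radius depending only on $\rho$, on which $\Xi$ is injective with an $O(1)$-Lipschitz holomorphic inverse, and whose image contains a fixed ball about $0$.

For $(\alpha,m)$ in a fixed neighbourhood of the origin, let $z^*$, $H(\alpha,m)$ and $b^*$ be the values of $\hat z$, $h$ and $b$ at $\Xi^{-1}(0,0,m,\alpha)$. Then $Tz^*=z^*$ and $[b^*]=o(1)$. All these quantities are real when $\alpha$ and $m$ are. Exchanging the two classes shows that $H$ is odd in $m$ and that $b^*_++b^*_-$ is even. So we may define analytic functions $\Phi$ and $R$ by
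$$
H(\alpha,m)=m\Phi(\alpha,m^2),\qquad\tfrac12(b^*_++b^*_-)=R(\alpha,m^2).
$$
As $d\to\infty$, $H$ and $R$ converge with all their derivatives to the solution of (\ref{mf}). For small $q_0$, (\ref{mf2}) now gives Lemma \ref{lem-main}(a).

We record one more fact. Set $\varphi=-s\,\partial_mz^*$. In the limit $z^*_\pm=R\mp m$, and $[\varphi]=o(1)$ by Cauchy's estimates. Differentiating $Tz^*=z^*$, we find that for $|\alpha|\le\alpha_0$ and $m^2\le q_0$,
\begin{equation}\label{eig}
\|\varphi-1\|_\infty\le\rho,\qquad\varphi=K_{b^*}(\varphi+\partial_mH).
\end{equation}

\subsection{Comparison with the recursion}

From now on $h=h(y)$ and $m=m(y)$, and $\psi$ and $T$ are taken at $(\alpha,h)$. Set $x(S,v)=-\log(1-\nu_S(\sigma_v))$, which is $0$ for $v\in S$. Emptying the neighbours of $v$ one at a time gives
\begin{equation}\label{rec1}
z(S,v)=\sum_{i=1}^dx\left(S\cup\{v,v+e_1,\ldots,v+e_{i-1}\},\ v+e_i\right).
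\end{equation}
For $v\notin S$, comparing the weights of $I$ and $I\cup\{v\}$ gives
\begin{equation}\label{rec2}
e^{x(S,v)}=1+\gl_{S,v}e^{-z(S,v)},\qquad
\gl_{S,v}=\gl e^{s_v\xi}\,\nu_{S'}\left(e^{-s_v(M-y)/B^2-1/2B^2}\right),
\end{equation}
where $S'=S\cup\{v\}\cup\partial v$. Finally, for all $u$ and $v$,
\begin{equation}\label{rec3}
x(S\cup\{u\},v)-x(S,v)=-\log\left(1+\frac{\Cov_S(\sigma_u,\sigma_v)}{(1-\nu_S(\sigma_u))(1-\nu_S(\sigma_v))}\right).
\end{equation}
For a walk $\gamma$ ending at $v$ write $x(\gamma)=x(S(\gamma),v)$ and $z(\gamma)=z(S(\gamma),v)$. These functions are invariant. By Lemma \ref{lem-local} and (\ref{rec2}), $m=O(\delta)$. So $m^2\le q_0$, and $z^*=z^*(\alpha,m)$ is defined.

\begin{lemma}\label{lem-compare}
Each of $|h-H(\alpha,m)|$, $|\bar R(y)-R(\alpha,m^2)|$ and $|z-z^*|_*$ is $\tO(\eta)$, where $\eta=\beta_1^2+1/N$.
\end{lemma}

\pf All sets in this proof have size at most $d^3$. By (\ref{smooth}) and (\ref{loc}), adding a vertex $u$ to $S$ changes $\nu_S(M)$ by $O(|\Cov_S(M,\sigma_u)|)\lesssim B\beta_1+1$. So $\nu_{S'}(M)=\nu(M)+\tO(B\beta_1+1)$. Expanding the exponential in (\ref{rec2}) and using (\ref{loc}), we get $\log(\gl_{S,v}/\gl)=s_vh+\tO(\beta_1/B+B^{-2})$. Thus for $v\notin S$,
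\begin{equation}\label{approx}
d\,x(S,v)=\psi(z(S,v))+\tO(\eta),\qquad d\,\nu_S(\sigma_v)=-\psi'(z(S,v))+\tO(\eta).
\end{equation}

Let $\zeta$ equal $z$ on self-avoiding tame walks and $1$ on the rest of $\cW$. By (\ref{tame}) and Lemma \ref{lem-local}, $\|\zeta-1\|_\infty\le\delta$. Let $\gamma$ be self-avoiding and tame. The $i$th term of (\ref{rec1}) for $z(\gamma)$ is $x(\gamma i)$, except that when $\gamma$ has length $L$ the walk $\gamma i$ has forgotten the set $S_0$. By (\ref{rec3}) and (\ref{cov}), forgetting $S_0$ costs $\tO(\sum_{u\in S_0}(\Gamma(u,v_{L+1})+\beta_1^2))$. By (\ref{far}) this has mean $\tO(\eta)$ over $\gamma$ and $i$. Using (\ref{approx}) and the second property of $\chi$, we conclude that
$$
|T\zeta-\zeta|_*\lesssim\eta .
$$

Take the interval from $1-\delta$ to a point slightly larger than $e^\delta$. Since $\phi(\phi(1-\delta))>1-\delta$, the map $\phi(x)=e^{1-x}$ sends it into its interior. As $\alpha_0$ is small and $h$ and $J/d$ are $o(1)$, all the iterates $T^j\zeta$ take values in this interval. By (\ref{LY2}), $[T^j\zeta]=o(1)$ for $j\ge L$.

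Set $g^j=T^{j+1}\zeta-T^j\zeta$. By (\ref{diff}) and (\ref{star}), $|g^j|_*\lesssim\eta$ for $j\le2L$, and $\|g^j\|_\infty\lesssim\eta$ for $L\le j\le2L$. Then (\ref{reg}) gives $[g^{2L}]\lesssim\eta$. So $\zeta'=T^{2L}\zeta$ satisfies
$$
|\zeta'-z|_*\lesssim\eta,\qquad[\zeta']=o(1),\qquad\|T\zeta'-\zeta'\|\lesssim\eta .
$$
By the contraction in Section \ref{sec-rec}, $\|\zeta'-\hat z\|\lesssim\eta$, where $\hat z$ has parameters $(\zeta'_+,\zeta'_-,h,\alpha)$. Now use (\ref{approx}) with $S=\emptyset$, together with $d\,\nu(\sigma_v)=\bar R(y)+s_vm$. It shows that at these parameters $b_\pm=\bar R(y)\pm m+\tO(\eta)$. Hence
$$
\Xi(\zeta'_+,\zeta'_-,h,\alpha)=(0,0,m,\alpha)+\tO(\eta).
$$
The lemma follows, since $\Xi^{-1}$ is $O(1)$-Lipschitz and so, by Cauchy's estimates, is the dependence of $\hat z$ on its parameters. \qed

Since $\beta_1\lesssim N^{-c}$, this proves Lemma \ref{lem-main}(b).

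\subsection{Improving the error}

By Lemma \ref{lem-compare}, (\ref{cov}) and the second part of Lemma \ref{lem-walk}, the following lemma gives Lemma \ref{lem-main}(c), and so completes the proof.

\begin{lemma}\label{lem-boot}
If $\partial_mH(\alpha,m)\ge-d^{-2}$ then $\beta_1\lesssim N^{-0.45}$.
\end{lemma}

\pf It is enough to show that for $1\le k\le\lceil1/c\rceil$,
\begin{equation}\label{boot}
\beta_k\lesssim N^{-c}\beta_{k+1}+N^{-0.45}.
\end{equation}
Let $G=F_{S^\circ,v^\circ}$ attain the maximum that defines $\beta_k$. All sets below have size at most $(k+1)d^3$. Let $\varsigma^2$ be the largest value of $\Var_S(G)$ over such sets, and put
$$
\eta'=\frac1N+\varsigma\left(N^{-c}\beta_{k+1}+N^{-0.45}\right).
$$

First we bound $\varsigma$. Let $G_2=(G-\nu_{S^\circ}(G))^2$. By (\ref{smooth}) and (\ref{Fsmall}), adding a vertex to $S$ changes $\nu_S(G_2)$ by $\tO(N^{-c}\nu_S(G_2)+1/N)$. So it multiplies $\nu_S(G_2)+N^{-0.9}$ by $1+\tO(N^{-c})$. Passing from $S^\circ$ to $S$ through the empty set, we get $\varsigma\le2(\beta_k+N^{-0.45})$.

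By (\ref{smooth}), $\beta_k^2=\Cov_{S^\circ}(G,\sigma_{v^\circ})+\tO(1/N)$. So (\ref{boot}) will follow once we show that
\begin{equation}\label{goal}
|\Cov_{S^\circ}(G,\sigma_{v^\circ})|\lesssim\eta' .
\end{equation}

\noindent{\em The linearized recursion.} Reweight $\nu$ by $e^{aG}$, and let a dot denote the derivative at $a=0$. The identities (\ref{rec1}) and (\ref{rec3}) still hold. So does (\ref{rec2}), with an extra factor $e^{a(G(I\cup\{v\})-G(I))}$ inside the expectation. We have
\begin{equation}\label{dot0}
\dot x(S,v)=\frac{\Cov_S(G,\sigma_v)}{1-\nu_S(\sigma_v)},\qquad\mbox{and so}\qquad|\dot x|,\ |\dot z|\lesssim\frac1N+\varsigma\beta_{k+1}.
\end{equation}
The exponential in the formula for $\gl_{S,v}$ has standard deviation $\tO(1/B)$. So the derivative of $\log\gl_{S,v}$ is $\tO(1/N+\varsigma/B)$, and
\begin{equation}\label{dot1}
\dot x(S,v)=-\nu_S(\sigma_v)\dot z(S,v)+\tO(\eta').
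\end{equation}
Let bars denote centring under $\nu_S$. Applying (\ref{smooth}) at $v$ and then at $u$, and then using (\ref{Fsmall}), we obtain
$$
\nu_S(\bar G\bar\sigma_u\bar\sigma_v)=\nu_S(\bar G\bar F_{S,u}\bar F_{S,v})+\tO(\Gamma(u,v))=\tO(\Gamma(u,v)+\eta').
$$
The left side is the derivative of $\Cov_S(\sigma_u,\sigma_v)$. Differentiating (\ref{rec3}), and bounding the other terms by (\ref{cov}) and (\ref{dot0}), gives
\begin{equation}\label{dot2}
|\dot x(S\cup\{u\},v)-\dot x(S,v)|\lesssim\Gamma(u,v)+\eta' .
\end{equation}

Define $f(\gamma)=s(\gamma)\dot z(\gamma)$ on $\cW$. This function need not be invariant. Write $K=K_{b^*}$. Differentiate (\ref{rec1}), forget $S_0$ using (\ref{dot2}) and (\ref{far}), and apply (\ref{dot1}). By (\ref{approx}) and Lemma \ref{lem-compare}, the resulting coefficients $d\,\nu_S(\sigma_v)$ differ from $\chi b^*$ by $\tO(N^{-2c})$ on average. In view of (\ref{dot0}), we get
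$$
|f-Kf|_*\lesssim\eta' .
$$
Set $\hat f=K^{3L}f$ and $g=K^L(f-Kf)$. By (\ref{star}),
\begin{equation}\label{lin}
|f-\hat f|_*\lesssim\eta',\qquad\hat f-K\hat f=K^{2L}g,\qquad\|g\|_\infty\lesssim\eta' .
\end{equation}

\noindent{\em Solving the linear equation.} Let $\|\cdot\|_2$ be the $L^2$ norm for a uniformly random walk of length $L$ with a uniformly random start. We show that $\|\hat f\|_2\lesssim\eta'$.

For $E\subseteq[d-1]$ let $w_E(\gamma)$ be $-1$ raised to the sum of the coordinates in $E$ of the endpoint of $\gamma$. Each function on $\cW$ has a unique expansion $g=\sum_Ew_Eg_E$ with the $g_E$ invariant, and $\|g\|_2^2=\sum_E\|g_E\|_2^2$. On the $E$th component $K$ acts as $K_E:=K_{\epsilon_Eb^*}$, where $\epsilon_E$ is $-1$ if the last step is in $E$ and $1$ otherwise. So
$$
\hat f_E=K_E\hat f_E+g'_E,\qquad g_E'=K_E^{2L}g_E .
$$
For $L\le j\le2L$ we have $\|K_E^jg_E\|_\infty\lesssim\|g_E\|_2$, because the last $L$ steps are averaged over. Hence $\|g'_E\|\lesssim\|g_E\|_2$ by (\ref{reg}). Also, by (\ref{LY}),
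\begin{equation}\label{flat}
[\hat f_E]\le o(1)\|\hat f_E\|_\infty+O(\|g'_E\|).
\end{equation}

We claim that $\|\hat f_E\|_\infty\le d^2\|g'_E\|$ for $E\ne\emptyset$. Suppose not, and rescale so that $\max|\hat f_E|/\varphi=1$, with $\varphi$ as in (\ref{eig}). Then $\|g'_E\|=O(d^{-2})$ and $[\hat f_E]=o(1)$. Since $|\hat f_E|\le K|\hat f_E|+O(d^{-2})$, the maximum of $|\hat f_E|$ is $1+O(\rho)$ for each of the two values of $s$. So $|\hat f_E|\ge1/2$ everywhere, and the sign of $\hat f_E$ depends only on $s$. Therefore
$$
|\hat f_E|=K_{\epsilon b^*}|\hat f_E|+O(d^{-2}),\qquad\mbox{where $\epsilon=\epsilon_E$ or $\epsilon=-\epsilon_E$.}
$$
In either case some letter $i$ has $\epsilon=-1$, since $E$ is neither empty nor all of $[d]$. Let ${\bf 1}_i$ indicate that the last step is $i$. Then $|\hat f_E|\le K|\hat f_E|-K{\bf 1}_i+O(d^{-2})$. By (\ref{eig}) and the hypothesis of the lemma, $K\varphi\le\varphi+2d^{-2}$. Iterating twenty times gives
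$$
|\hat f_E|\le\varphi-K^{20}{\bf 1}_i+O(d^{-2}).
$$

Now extend any walk by nineteen random steps followed by $i$. With probability $1-o(1)$, $\chi=1$ at the first nineteen steps, the twenty letters are distinct, and the endpoint is at distance more than $1$ from the original walk. (The last of these fails with probability $O(d^2p_{19}^*)$.) In that case $\chi=1$ at the twentieth step too. So $K^{20}{\bf 1}_i\ge1/(2d)$ everywhere. This gives $|\hat f_E|<\varphi$ everywhere, a contradiction, and the claim is proved. Summing squares, $\sum_{E\ne\emptyset}\|\hat f_E\|_2^2\lesssim\eta'^2$.

For $E=\emptyset$ we use the fact that $M$ is held in place. Let $a_\pm=(\hat f_\emptyset)_\pm$, the averages of $\hat f$ over the even and the odd walks of length $0$. By (\ref{dot0}) and (\ref{dot1}),
$$
\frac1N\Cov_\emptyset(G,M)=-\frac1N\sum_v\nu(\sigma_v)(1-\nu(\sigma_v))f(v)+\tO(\eta').
$$
By (\ref{loc}) the left side is $\tO(\varsigma B/N)=\tO(\eta')$. So a combination of $a_+$ and $a_-$ with both coefficients $1+O(\rho)$ is $\tO(\eta')$. On the other hand, the equation for $\hat f_\emptyset$ and (\ref{flat}) give $|a_+-a_-|\le O(\rho)(|a_+|+|a_-|)+\tO(\eta')$. The constants in these $O(\rho)$ terms are absolute. Hence $a_\pm\lesssim\eta'$, and $\|\hat f_\emptyset\|_\infty\lesssim\eta'$ by (\ref{flat}).

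So $\|\hat f\|_2\lesssim\eta'$. With (\ref{lin}) and (\ref{dot1}), this shows that for a random walk $\gamma$ of length $L$ with a uniform start,
\begin{equation}\label{avg}
\E\left(|\dot x(\gamma)|;\ \gamma\mbox{ self-avoiding}\right)\lesssim\eta' .
\end{equation}

\noindent{\em Returning to $(S^\circ,v^\circ)$.} Let $v_0,\ldots,v_{2L}$ be a random walk from $v^\circ$. Let $S^j=S^\circ\cup S((v_0,\ldots,v_j))$ and $\Pi_j=\prod_{i<j}d\,\nu_{S^i}(\sigma_{v_i})$. Iterating (\ref{dot1}) and the derivative of (\ref{rec1}) gives
$$
|\dot x(S^\circ,v^\circ)|\le\E\left(\Pi_{2L}|\dot x(S^{2L},v_{2L})|\right)+\tO(\eta')\sum_{j<2L}\E\,\Pi_j .
$$
The $i$th factor of $\Pi_j$ is at most $3$, and is $0$ if $v_i$ repeats an earlier vertex. If $(v_0,\ldots,v_i)$ is self-avoiding and tame and $v_i\notin(S^\circ)^*$, then $v_i$ is remote from $S^i$ by (\ref{tame}). In that case the factor is at most $1+2\delta$, by Lemma \ref{lem-local} and (\ref{rec2}). So by Lemma \ref{lem-walk}, except with negligible probability, $\Pi_j\le3^J(1+2\delta)^{2L}\lesssim1$ for all $j$. Also $\Pi_j\le9^L$ always.

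Only self-avoiding walks contribute to the first term. Let $\gamma=(v_L,\ldots,v_{2L})$. The vertices of $S^{2L}\setminus S(\gamma)$ lie in $S^L$, which is determined by the first $L$ steps. So by (\ref{dot2}) and (\ref{far}), replacing $\dot x(S^{2L},v_{2L})$ by $\dot x(\gamma)$ costs $\tO(\eta')$ on average. Since $p_L^*\lesssim1/N$, the law of $\gamma$ has density $\tO(1)$ with respect to the law in (\ref{avg}). Hence $|\dot x(S^\circ,v^\circ)|\lesssim\eta'$, and by (\ref{dot0}) this is (\ref{goal}). \qed

\end{document}
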